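\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\define}{\textbf}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ev}{ev}
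\DeclareMathOperator{\Bx}{Box}
\DeclareMathOperator{\Mir}{Mir}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A mirror theorem for quotients of Calabi-Yau orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group $\Gamma$ act by lattice automorphisms on a Batyrev-Borisov mirror pair $(X,X^*)$ of Calabi-Yau orbifolds. For hypersurfaces, Stapledon showed that the two Hodge diamonds are mirror as diamonds of representations, up to a determinant. We strengthen this equality of characters to a genus zero mirror theorem for $[X/\Gamma]$. Along the toric K\"ahler parameters, the quantum connection on the entire cohomology of the sector of any $\gamma\in\Gamma$ is isomorphic to the Gauss-Manin connection of the $\gamma$-fixed locus of $X^*$, twisted by the determinant of the $\gamma$-fixed lattice. The isomorphisms are equivariant and respect Hodge filtrations. The dimension and codimension are arbitrary, and $\Gamma$ need not be abelian or preserve the volume form.
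\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mirror symmetry makes two predictions about a mirror pair $(X,X^*)$ of $n$-dimensional Calabi-Yau varieties. The first is the numerical relation $h^{p,q}(X)=h^{n-p,q}(X^*)$. The second, which goes back to \cite{COGP}, is much stronger. It asserts that the quantum connection of $X$, which counts rational curves, is isomorphic to the Gauss-Manin connection of the family $X^*$. For complete intersections in toric varieties, the first prediction was proved by Batyrev and Borisov \cite{BBMirror}. The mirror theorems of Givental \cite{Giv} and Iritani \cite{Iri} establish the second for classes restricted from the ambient space.

Stapledon \cite{Sta} introduced a finite group into the first prediction. Let $\Gamma$ be a group of automorphisms of a lattice $M$ which preserves a reflexive polytope, and let $X$ and $X^*$ be invariant mirror hypersurfaces. His Theorem~6.1 is a duality between their equivariant stringy invariants. For equivariant, crepant, toric resolutions, it gives isomorphisms of representations
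\begin{equation}\label{e:Stapledon}
H^{p,q}(X)\cong\det(M)\otimes H^{n-p,q}(X^*).
\end{equation}
He proposed that the quotients by $\Gamma\subseteq\SL(M)$ are new mirror pairs. His proof compares characters, and does not involve curves or periods.

We prove the second prediction for these quotients. Let $X$ and $X^*$ be the complete intersections attached to dual nef-partitions, in $\Gamma$-equivariant, projective, crepant toric orbifolds. For $\gamma\in\Gamma$, the cohomology of the fixed locus $X^\gamma$ carries a quantum connection, which counts rational curves in $X$ that are rotated by $\gamma$. It is defined over a ring $\cR_\gamma$ of power series in the $\gamma$-invariant toric K\"ahler parameters. The same parameters are the coefficients of the equations of $X^*$, and the cohomology of $(X^*)^\gamma$ forms an $\cR_\gamma$-module $\cH_\gamma$ with a Gauss-Manin connection. In Theorem~\ref{t:mirror}, we construct isomorphisms
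\begin{equation}\label{e:main}
H^*(X^\gamma)\otimes\cR_\gamma\;\cong\;\det(M^\gamma)\otimes\cH_\gamma\qquad(\gamma\in\Gamma)
\end{equation}
which identify the two connections, respect the Hodge filtrations, and commute with $\Gamma$. Taking $\gamma=1$, forgetting the connections and passing to graded pieces gives \eqref{e:Stapledon}. Taking invariants in the sum over all $\gamma$ gives a mirror theorem for the whole Chen-Ruan cohomology of $[X/\Gamma]$, including the classes which do not come from the ambient space (Corollary~\ref{c:quotient}).

The closest earlier mirror theorems concern toric stacks \cite{CCK,CCIT} and the ambient cohomology of their complete intersections \cite{Iri,Wang}. For a class of smooth Batyrev hypersurfaces, Hodge-theoretic mirror symmetry on all of cohomology follows from homological mirror symmetry \cite{GHHPS,GPS,GS}. The ambient space of $[X/\Gamma]$ is in general not a toric stack, even for cyclic $\Gamma$, because $\Gamma$ can act non-trivially on the Picard group. To our knowledge, no mirror theorem was known for the resulting twisted sectors.

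For example, let $X\subseteq\P^2\times\P^2$ be a symmetric hypersurface of bidegree $(3,3)$, let $\gamma$ exchange the factors, and let $H$ be the sum of the two hyperplane classes. The fixed locus in the mirror contains an elliptic curve. In Section~\ref{s:bicubic}, its periods give the quantum product
\[
H\star 1_\gamma=(1+72\,\mathsf q+7452\,\mathsf q^2+\cdots)\,H\cdot 1_\gamma .
\]

The proof expresses both sides of \eqref{e:main} through one complex. For $\gamma=1$, this is the double Koszul complex of Borisov and Mavlyutov \cite{BM}, which Borisov \cite{Bor} equipped with a flat connection. For general $\gamma$, we replace its semigroup ring by a space of functions on twisted loops in a torus, modelled on Lepowsky's twisted lattice modules \cite{Lep}. A finite Fourier transform exchanges this space with its mirror. Sections~\ref{s:cohomology} and~\ref{s:hyper} compute the Gauss-Manin connection from the complex, and Section~\ref{s:quasimaps} computes the quantum connection. The latter computation uses Zhou's wall-crossing theorem \cite{Zhou}. It also adapts the graph space method of \cite{Giv,CK,CCK} to a source curve with a twisted base point, and extends the quasimap Serre duality of Heath and Shoemaker \cite{HS} to non-ambient classes.

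Our result has the following limits. We assume that equivariant orbifold models exist, whereas Stapledon's stringy identity needs no such models. We do not deform in the directions of the $\gamma$-twisted classes or of non-toric divisors, and we do not compare pairings or integral structures.

\medskip
\noindent
{\it Notation and conventions.}
We work over $\C$, and cohomology has complex coefficients. An orbifold is a smooth Deligne-Mumford stack, and has the same cohomology as its coarse space. We write $e(x)=\exp(2\pi i x)$, also for $x$ in the complexified cocharacter lattice of a torus. The symbols $\lfloor c\rfloor$ and $\{c\}$ denote the integer and fractional parts of a vector. The factors $\pm2\pi i$ arising from Tate twists are absorbed into the comparison of de Rham and singular cohomology.

\section{Fixed loci and cones}\label{s:cones}

In this section we fix the geometric setting, and describe fixed loci in toric terms.

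Let $M'$ and $N'$ be dual lattices of rank $d$. Let $P_1,\dots,P_k\subseteq M'_\R$ and $P_1^*,\dots,P_k^*\subseteq N'_\R$ be dual nef-partitions with non-zero parts, and assume that $n=d-k\ge1$. For $k=1$, these are dual reflexive polytopes. Put $M=M'\oplus\Z^k$ and $N=N'\oplus\Z^k$, and let $\deg$ be the sum of the last $k$ coordinates. The cone $C$ spanned by the $P_j\times e_j$ is dual to the cone $\check C$ spanned by the $P_j^*\times e_j$ \cite{BBCones}. Let $\Gamma\subseteq\GL(M')$ be a finite group which permutes the $P_j$. It acts on $M$ and $N$, permuting the last $k$ coordinates and preserving both cones.

We fix a $\Gamma$-invariant projective fan $\Sigma$ over a lattice triangulation of the boundary of $\conv(\bigcup P_j^*)$, and a fan $\Sigma^*$ of the same kind for $\conv(\bigcup P_j)$. Let $Y$ be the toric orbifold of $\Sigma$, let $L_j$ be the globally generated line bundle with polytope $P_j$, and put $E=\bigoplus L_j$. The total space $Z$ of $E^\vee$ is a toric orbifold with torus $T=N\otimes\C^*$. Its fan has support $\check C$, and its set $R$ of ray generators lies in degree one. There is a proper map
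\[
\pi\colon Z\to Z_0=\Spec\C[C\cap M].
\]
For a face $F$ of $C$, let $T_F\subseteq Z_0$ be the corresponding orbit, and put $F^*=\check C\cap F^\perp$.

An element $f=\sum f_mx^m$ of degree one in $\C[C\cap M]$ is both a section of $E$ and a function on $Z$. It is \define{non-degenerate} if its restriction to $T_F$ has no critical point for any $F\ne\{0\}$. The section is then transverse to zero, and cuts out a Calabi-Yau orbifold $X\subseteq Y$ of dimension $n$. We assume that $f$ is non-degenerate and $\Gamma$-invariant. Exchanging $M$ and $N$ gives the mirror objects, which we mark with a star.

Let $V=\C^R$, let $\tilde T=(\C^*)^R$, and let $G$ be the kernel of $\tilde T\to T$. Then $Z=[V^{ss}/G]$, where $x\in V^{ss}$ if $\{v\mid x_v=0\}$ spans a cone of the fan. The group $\Gamma$ permutes the coordinates. Until Section~\ref{s:mirror}, we fix an element $\gamma\in\Gamma$. Its \define{fixed locus} is the orbifold
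\[
Z^\gamma=[\{(h\gamma,x)\in G\gamma\times V^{ss}\mid h\gamma x=x\}/G],
\]
and $Y^\gamma$ and $X^\gamma$ are defined in the same way. For a manifold this is the usual fixed locus, and for $\gamma=1$ it is the inertia stack. Following \cite{FG}, we grade its cohomology by
\[
H^{p,q}_\gamma(X)=H^{p-\age,\,q-\age}(X^\gamma),
\]
where $\age$ is the locally constant age of $h\gamma$ on the tangent bundle.

Let $E^\gamma$ be the fixed subbundle of $E$ on $Y^\gamma$. Then $Z^\gamma$ is the total space of its dual, and $X^\gamma$ is the transverse zero locus of its section $f$. Since $TZ|_X$ has a filtration with quotients $TX$, $E$ and $E^\vee$, we have
\begin{equation}\label{e:age}
\age(TZ)=\age(TX)+k-\rk E^\gamma .
\end{equation}

A bar over a vector denotes its average under $\langle\gamma\rangle$, and $\bar M$ and $\bar N$ denote the images of $M$ and $N$ under averaging. The identity component $S$ of $T^\gamma$ has character lattice $\bar M$, and has finitely many orbits on $Z_0^\gamma$. A non-zero invariant covector is non-zero on the fixed subspace. Hence
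\begin{equation}\label{e:nocrit}
f\text{ has no critical point on any $S$-orbit in $Z_0^\gamma$ other than the vertex.}
\end{equation}
Let $A$ be the operator which is zero on invariant vectors and equals $(1-\gamma)^{-1}$ on vectors of average zero. It is a polynomial in $\gamma$. For $\nu\in N^\gamma_\Q$ and $v\in N$, put
\[
T_\nu=\{t\in T\mid\gamma(t)=e(\nu)t\},\qquad t_v=e(Av)\in T_{\bar v}.
\]
Taking logarithms shows that $T_\nu$ is non-empty exactly when $\nu\in\bar N$. It also shows that $v\mapsto t_vS$ is a bijection from $\{v\in N\mid\bar v=\nu\}/(1-\gamma)N$ to the set of components of $T_\nu$.

Let $R/\gamma$ be the set of orbits $o$ of $\gamma$ on $R$, and let $\bar v_o$ be the average of $o$. We identify $c\in\Q^{R/\gamma}$ with the invariant vector in $\Q^R$ whose coordinates on $o$ equal $c_o/|o|$. We write $1_o$ for the basis vectors, and $\nu(c)=\sum c_o\bar v_o$. The support of $c$ is a subset of $R$. Every $\nu\in\check C\cap\bar N$ equals $\nu(c)$ for a unique $c=c(\nu)\ge0$ whose support spans a cone. Let $\Bx$ be the finite set of those $c(\nu)$ with all $c_o<1$.

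The fixed parts of the $\gamma$-invariant cones form a simplicial fan with support $\check C^\gamma$. Let $\bar Z$ be its toric variety, with torus $S$. For $c\ge0$, let $\bar Z(c)$ be the orbit closure given by the support of $c$. It is empty if the support does not span a cone. Finally, put $\kappa=\frac12(\rk M-\rk M^\gamma)$, and for $c\in\Q^{R/\gamma}$ put
\[
Z_c=[T_{\nu(c)}\times(V^{ss})^{e(c)\gamma}/\tilde T^\gamma],
\]
where $a\in\tilde T^\gamma$ sends $(t,x)$ to $(ta^{-1},ax)$.

\begin{lemma}\label{l:fixed}
Let $\tilde t\in\tilde T$ denote a lift of $t$.
\begin{enumerate}
\item The map $(t,x)\mapsto(\tilde t\,e(c)\gamma\,\tilde t^{-1},\tilde tx)$ identifies $Z_c$ with an open and closed substack of $Z^\gamma$ which depends only on $\{c\}$. We have $Z^\gamma=\coprod_{c\in\Bx}Z_c$.
\item For $v\in o$, the resulting isomorphism $Z_c\cong Z_{c+1_o}$ multiplies $t$ by $t_v$, and changes only the coordinates of $x$ indexed by $o$.
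\item For $c\in\Bx$, the coarse space of $Z_c$ is $T_{\nu(c)}\times^S\bar Z(c)$, and $\age(TZ)=\deg\nu(c)+\kappa$ on $Z_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\tilde T$-conjugacy class of $h\gamma\in\tilde T\gamma$ is determined by the products $\prod_{v\in o}h_v$, and its centralizer in $\tilde T$ is $\tilde T^\gamma$. Also, $\tilde t\,e(c)\gamma\,\tilde t^{-1}$ lies in $G\gamma$ exactly when $t\in T_{\nu(c)}$. Thus $Z_c$ is the locus in $Z^\gamma$ where these products equal $e(c_o)$. Given a point $(h\gamma,x)$, write $h=e(a)$ and $c_o=\sum_{v\in o}a_v$, so that $\nu(c)\in\bar N$. If $c_o\notin\Z$, then $x$ vanishes on $o$. These orbits therefore span a cone, and their averages are linearly independent. Hence $c$ is rational and $\{c\}\in\Bx$. This proves (1).

For (2), apply $e(A\,\cdot\,)$ to the basis vector of $\Z^R$ indexed by $v$. This gives a lift $\tilde t_v$ of $t_v$ which is supported on $o$ and satisfies $\tilde t_v\,e(c+1_o)\gamma\,\tilde t_v^{-1}=e(c)\gamma$.

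If $c\in\Bx$, then $V^{e(c)\gamma}$ consists of the $\gamma$-invariant vectors which vanish on the support of $c$. This gives the coarse space in (3). The eigenvalues of $e(c)\gamma$ on $\C^o$ are $e((c_o+j)/|o|)$ for $0\le j<|o|$, so the age on $V$ is $\sum c_o+\frac12(|R|-|R/\gamma|)$. Subtracting the age $\frac12(\dim G-\dim G^\gamma)$ on the Lie algebra of $G$ completes the proof.
\end{proof}

\section{The twisted Koszul complex}\label{s:koszul}

We next construct the complex which underlies both sides of \eqref{e:main}, and show that it is symmetric in $M$ and $N$.

Decompose the regular functions on the varieties $T_\nu$ according to their weight under $S$:
\[
W=\bigoplus_{\nu\in\bar N}\C[T_\nu]=\bigoplus_{\mu\in\bar M,\ \nu\in\bar N}W_{\mu,\nu}.
\]
For $m\in M$, let $\sx^m$ be multiplication by the character $x^m$. For $v\in N$, put $(\sy^vw)(t)=w(tt_v^{-1})$. These operators have bidegrees $(\bar m,0)$ and $(0,\bar v)$. On $W_{\mu,\nu}$ they satisfy
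\begin{equation}\label{e:Heisenberg}
\sx^m\sy^v=e(\langle m,Av\rangle)\,\sy^v\sx^m,\qquad
\sx^{\gamma m}=e(-\langle m,\nu\rangle)\,\sx^m,\qquad
\sy^{\gamma v}=e(-\langle\mu,v\rangle)\,\sy^v .
\end{equation}

\begin{definition}
Let $\cW$ be the sum of the $W_{\mu,\nu}$ with $\mu\in C$, $\nu\in\check C$ and $\langle\mu,\nu\rangle=0$. We regard it as the quotient of $\bigoplus_{\mu\in C,\,\nu\in\check C}W_{\mu,\nu}$ by the terms with $\langle\mu,\nu\rangle>0$. In this way $\sx^m$ and $\sy^v$ act on $\cW$ for $m\in C\cap M$ and $v\in\check C\cap N$.
\end{definition}

These operators commute on $\cW$. Indeed, both of their products vanish unless $\langle\bar m,\bar v\rangle=0$. In that case all the non-negative numbers $\langle m,\gamma^jv\rangle$ vanish, and so does $\langle m,Av\rangle$. In the mirror spaces $W^*$ and $\cW^*$, the operator $\sx^m$ is a translation and $\sy^v$ is a multiplication.

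\begin{lemma}\label{l:Fourier}
There is a natural isomorphism $\cW\cong\cW^*$ which preserves $\mu$ and $\nu$, and commutes with all $\sx^m$ and $\sy^v$.
\end{lemma}
\begin{proof}
On vectors of average zero, $(1-\gamma)^{-1}+(1-\gamma^{-1})^{-1}=1$. Therefore
\[
\langle Am,v\rangle+\langle m,Av\rangle=\langle m,v\rangle-\langle\bar m,\bar v\rangle .
\]
It follows that the first relation in \eqref{e:Heisenberg} holds on $W^*$ once $\sy^v$ is multiplied by $e(\langle\mu,v\rangle)$ on $W^*_{\mu,\nu}$. We make this modification. It has no effect on $\cW^*$, where $\sy^v$ kills $W^*_{\mu,\nu}$ unless $\langle\mu,v\rangle=0$.

Consider modules with actions of $M$ and $N$ satisfying this relation. Let $U$ be the universal one generated by a vector which is fixed by $\sx^m$ for $\bar m=0$ and by $\sy^v$ for $v\in(1-\gamma)N$. It is graded by $\bar M\times\bar N$. Each graded piece has dimension at most the order $\delta$ of the torsion subgroup of $N/(1-\gamma)N$.

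The indicator function of $S\subseteq T^\gamma$ is such a vector, and generates $W$. The constant function $1$ on $(T^*)^\gamma$ is also such a vector, and generates $W^*$. Both $T^\gamma$ and $(T^*)^\gamma$ have $\delta$ components, the latter because its character group is $N/(1-\gamma)N$. So all graded pieces of $W$ and $W^*$ have dimension $\delta$, and the surjections $U\to W$ and $U\to W^*$ are isomorphisms.
\end{proof}

Put $\sy_o=\sum_{v\in o}\sy^v$. If $o\subseteq\mu^\perp$, then on $\bigoplus_{\nu\in\bar N}W_{\mu,\nu}$ we have $\sy_o=|o|\,\sy^v$ for each $v\in o$, and this operator is invertible. In multi-index notation, every summand of $\cW$ can be written as
\begin{equation}\label{e:box}
W_{\mu,\nu}=\sy^{\lfloor c\rfloor}\,W_{\mu,\nu(\{c\})},\qquad c=c(\nu).
\end{equation}
Let $b_o$ act on $W_{\mu,\nu}\subseteq\cW$ as $\sy_o$ if the support of $c(\nu)+1_o$ spans a cone, and as zero otherwise. For $\xi\in M^\gamma_\C$ and $\eta\in N^\gamma_\C$, put
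\[
b_\xi=\sum_o\langle\xi,\bar v_o\rangle\,b_o,\qquad a^f_\eta=\sum_mf_m\langle m,\eta\rangle\,\sx^m .
\]
Let $a^0_\eta$ be the mirror counterpart of $b_\xi$, defined using $\Sigma^*$ and the $\sx^m$. The proof of the next lemma follows the theory of pure sheaves on fans \cite{BBFK,BL}.

\begin{lemma}\label{l:rigid}
There is an automorphism $\theta$ of $\cW$ such that $\theta a^f_\eta=a^0_\eta\theta$ for all $\eta$. It preserves $\nu$ and $\deg\mu$, and commutes with all $\sy^v$ and with the centralizer $C(\gamma)$.
\end{lemma}
\begin{proof}
Let $F$ be a $\gamma$-invariant face of $C$. For $\nu\in\bar N\cap F^\perp$, put $W_{F,\nu}=\bigoplus_{\mu\in F}W_{\mu,\nu}$. Keeping only the terms with $m\in F$ in $a^f$ and in $a^0$ gives two actions of $\mathcal A_F=\Sym(N^\gamma_\C/F^\perp)$ on $W_{F,\nu}$.

Both actions make $W_{F,\nu}$ a finitely generated free module. For $a^f$, we view $W_{F,\nu}$ as a product of copies of $\C[F\cap\bar M]$, one for each component of $T_\nu$. This ring is Cohen-Macaulay by Hochster's theorem \cite[Chapter~6]{BH}. Its spectrum maps finitely and $S$-equivariantly to $Z_0^\gamma$, so the logarithmic derivatives of $f$ form a system of parameters by \eqref{e:nocrit}. For $a^0$, the mirror of \eqref{e:box} writes $W_{F,\nu}$ as a finite sum of Stanley-Reisner rings of closed stars in a simplicial subdivision of $F^\gamma$. These rings are Cohen-Macaulay, and the linear functions form a system of parameters \cite[Chapter~5]{BH}.

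The group $(N\cap F^\perp)\rtimes C(\gamma)_F$ acts on $\bigoplus_{\nu\in F^\perp}W_{F,\nu}$ compatibly with both module structures, where $C(\gamma)_F$ is the stabilizer of $F$. The stabilizer of each $\nu$ acts through a finite group. By induction on $\dim F$, we construct equivariant graded isomorphisms $\theta_F$ from the first structure to the second, compatible with the projections to smaller faces. It suffices to treat one face in each $C(\gamma)$-orbit, and one $\nu$ in each orbit. For $F=\{0\}$, we take the identity.

The maps for the proper faces glue to an isomorphism between the two structures on $\bigoplus_{\mu\in\partial F}W_{\mu,\nu}$. We thus have two surjections from graded free modules onto one module, equivariant for a finite group. Each is the direct sum of the minimal free cover and a free module mapping to zero. The two sources have the same graded character, since they have the same underlying representation. Hence the two extra summands are isomorphic, and $\theta_F$ exists.

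On the part of $\cW$ of degree $\nu$, let $\theta$ be $\theta_F$ for $F=C\cap\nu^\perp$. The operator $\sy^v$ is the projection to $F\cap v^\perp$ followed by a translation, so it commutes with $\theta$.
\end{proof}

\begin{definition}
The \define{twisted Koszul complex} is $K=\cW\otimes\bigwedge M^\gamma_\C$. We give $W_{\mu,\nu}\otimes\bigwedge^j$ the bidegree
\[
p=j+\deg\nu-\deg\mu+\kappa-k,\qquad q=\deg\mu+\deg\nu+\kappa-k .
\]
For operators $a_\eta$ and $b_\xi$ depending linearly on $\eta$ and $\xi$, and dual bases $(\xi_i)$ and $(\eta_i)$, put
\[
\partial(a,b)=\sum_i a_{\eta_i}\otimes(\xi_i\wedge)+\sum_i b_{\xi_i}\otimes(\eta_i\,\lrcorner).
\]
We write $\mu+a$ for the operators $\langle\mu,\eta\rangle+a_\eta$, and $\nu+b$ for $\langle\xi,\nu\rangle+b_\xi$.
\end{definition}

The differential $\partial(a^f,b)$ has bidegree $(0,1)$. It is the graded part of $\partial(\mu+a^f,b)$ for the decreasing filtration by $p$. There is a natural isomorphism $\bigwedge M^\gamma_\C\cong\det(M^\gamma)\otimes\bigwedge N^\gamma_\C$ which exchanges exterior multiplication and contraction. Together with Lemma~\ref{l:Fourier}, it gives
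\begin{equation}\label{e:duality}
K^{p,q}\cong\det(M^\gamma)\otimes(K^*)^{n-p,q},
\end{equation}
because $\rk M^\gamma+2\kappa-2k=n$. This isomorphism carries $\partial(a,b)$ to the mirror differential $\partial(b,a)$.

\section{Cohomology of twisted sectors}\label{s:cohomology}

We now show that $K$ computes the cohomology of $X^\gamma$. Let $D_o$ denote the sum of the classes of the toric divisors of $Z$ indexed by $o$, and also its restrictions.

\begin{proposition}\label{p:cohomology}
For every non-degenerate, $\gamma$-invariant $f$, there is a natural isomorphism $H^*(X^\gamma)\cong H(K,\partial(\mu+a^f,b))$ with the following properties.
\begin{enumerate}
\item The degree and the Hodge filtration, shifted by the age, correspond to $p+q$ and to the filtration by $p$. The associated spectral sequence degenerates, and $H^{p,q}_\gamma(X)\cong H^{p,q}(K,\partial(a^f,b))$.
\item Cup product with $D_o$ corresponds to $b_o$.
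\item When $f$ varies in a family, the Gauss-Manin connection along a vector field $\vartheta$ corresponds to $\vartheta+\sum\vartheta(f_m)\sx^m$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first pass from $X^\gamma$ to $Z^\gamma$, as in the theory of Dwork cohomology \cite{DMSS}. Work over one component of $Y^\gamma$, put $k'=\rk E^\gamma$, and let $Z'$ be the restriction of the bundle $Z^\gamma$ to $X^\gamma$. On $Y^\gamma$ we have maps of complexes
\begin{equation}\label{e:Dwork}
\Omega^\bullet_{X^\gamma}[-2k']\to R\Gamma_{Z'}(\Omega^\bullet_{Z^\gamma},\dd+\dd f)\to(\Omega^\bullet_{Z^\gamma},\dd+\dd f).
\end{equation}
Locally $f=\sum s_jp_j$, where the $s_j$ are equations of $X^\gamma$ and the $p_j$ are fibre coordinates. The first arrow is the Gysin map, given by multiplication with $\bigwedge_j\dd s_j/s_j$ in local cohomology. It is a map of complexes because $\dd f$ kills this form.

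Filter the forms on $Z^\gamma$ by their degree minus their weight under scaling of the fibres. This filtration is exhaustive and vanishes in large index, and its graded differential is $\dd f$. The second arrow is a graded quasi-isomorphism, since the critical locus of $f$ lies in $Z'$. For the first arrow, the same assertion reduces \'etale locally to $f=sp$ on $\A^2$. On $\C[s^{\pm1},p]/\C[s,p]$, multiplication by $p$ is injective and multiplication by $s$ is surjective, so the cohomology of $\dd f$ is spanned by $\dd s/s$. Thus \eqref{e:Dwork} consists of filtered quasi-isomorphisms, with the Hodge filtration shifted by $k'$.

Next we compute the hypercohomology on $Z_c$ for $c\in\Bx$. On $\bar Z(c)$, consider the sheaf of algebras
\[
\mathcal C=\bigoplus_{\mathbf k\in\N^{R/\gamma}}\cO_{\bar Z(c+\mathbf k)}\,y^{\mathbf k}\otimes\bigwedge M^\gamma_\C,
\]
with formal variables $y_o$ and differential $\sum y_o\otimes(\bar v_o\,\lrcorner)$. On the chart of a cone $\sigma$, the part of weight $\mu$ is either zero or the Koszul complex of $M^\gamma_\C$ acting on the polynomial functions on the span of $\sigma\cap\mu^\perp$. Its cohomology is $x^\mu\bigwedge(\sigma\cap\mu^\perp)^\perp$. By Danilov's description of differential forms \cite[\S4]{Dan}, the part of $\mathcal C$ in which $|\mathbf k|$ and the exterior degree add up to $j$ is therefore a resolution of $\Omega^j$. The operators $\dd$ and $\dd f$ extend to $\mathcal C$, the former as exterior multiplication by $\mu$.

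Each $\bar Z(c+\mathbf k)$ has a fan with convex support, so its structure sheaf has no higher cohomology \cite[Theorem~9.2.3]{CLS}. Its regular characters are the $\mu\in C\cap\bar M$ orthogonal to $\nu(c+\mathbf k)$. We take global sections on $T_{\nu(c)}\times^S\bar Z(c)$, replace $y_o$ by $\sy_o$, and sum over $c$. By \eqref{e:box}, the result is $(K,\partial(\mu+a^f,b))$. The weight of $x^\mu$ under scaling is $\deg\mu$, so the bidegrees agree by \eqref{e:age} and Lemma~\ref{l:fixed}. The spectral sequence is the Hodge spectral sequence of $X^\gamma$. This proves (1).

Let $\psi$ be the piecewise linear function which is $1$ on $o$ and $0$ on the rest of $R$. Choose $\psi_\sigma\in M^\gamma_\C$ agreeing with $\psi$ on each cone $\sigma$ of $\bar Z$. The differential of the \v Cech cochain $(\psi_\sigma)$ shows that $y_o$ is cohomologous to the cocycle $(\psi_\sigma-\psi_{\sigma'})$, which represents $D_o$. This proves (2).

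Finally, \eqref{e:Dwork} and the resolution are also defined for forms on the total space of a family, and are linear over forms from the base. They therefore respect the Gauss-Manin connections, which gives (3).
\end{proof}

We will also need a topological description. For a space $U$ over $Z_0$, write $H^*(U,f)=H^*(U,\{\re f<0\})$. Suppose that $U$ is an orbifold with a $\C^*$-action for which $f$ has weight one. Then $H^*(U,f)$ is the hypercohomology of $(\Omega^\bullet_U,\dd+\dd f)$. This is the comparison theorem for exponential twists of regular holonomic modules \cite{Sab}, applied to the direct image of $\cO_U$ under $f$. It is compatible with pull-backs, with products, and with the maps from cohomology supported in $f^{-1}(0)$. Hence the isomorphism of Proposition~\ref{p:cohomology} factors as
\begin{equation}\label{e:iota}
H^*(X^\gamma)\xrightarrow{\ \iota\ }H^*(Z^\gamma,f)\cong H(K,\partial(\mu+a^f,b)),
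\end{equation}
where $\iota$ is the Thom isomorphism onto $H^*_{X^\gamma}(Y^\gamma)$ followed by pull-back.

\section{The hypergeometric operator}\label{s:hyper}

In this section we bring the Gauss-Manin connection of $(X^*)^\gamma$ into a normal form.

Let $l$ be a common denominator for the sets $\Bx$ of all elements of $\Gamma$. Choose a $\Gamma$-invariant, strictly convex, piecewise linear function $\lambda$ on the fan of $Z$ with $\lambda(R)\subseteq l\Z$. The \define{mirror family} $X^*$ is defined by
\[
g=\sum_{v\in R}Q_vx^v,\qquad Q_v=g_vu^{\lambda(v)},
\]
over $B=\Spec\C[g_v^{\pm1/l},u]$. Since $\lambda$ induces a triangulation, the term of lowest order in $u$ of the principal determinant of $g$ is a monomial \cite[Chapter~10]{GKZ}. So there is an affine neighbourhood of $\{u=0\}$ on which $g$ is non-degenerate whenever $u\ne0$.

We restrict to the fixed locus $B^\gamma$, with coordinates $g_o^{1/l}$ and $u$. Put
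\[
\cR_\gamma=\C[g_o^{\pm1/l}][[u]],\qquad Q^c=\prod_oQ_o^{c_o},\qquad\vartheta_o=g_o\,\partial/\partial g_o .
\]
A vector $\beta\in\frac1l\Z^{R/\gamma}$ with $\nu(\beta)=0$ is an invariant curve class on $Y$, with $D_o\cdot\beta=\beta_o$. The series in the $Q^\beta$ with $\beta$ in the Mori cone form a subring $\C[[Q]]\subseteq\cR_\gamma$.

After rescaling $W_{\mu,\nu}$ by $Q^{c(\nu)}$, the operator $Q_o\sy_o$ becomes
\[
b^Q_o=Q^{c(\nu)+1_o-c(\nu+\bar v_o)}\,\sy_o .
\]
By convexity, it has coefficients in $\C[[Q]]$ and constant term $b_o$. Define $b^Q_\xi$ in the same way as $b_\xi$. With a further variable $z$, put $\nabla_o=z\vartheta_o+z\,c_o(\nu)+b_o^Q$.

Define rational functions $\phi_c(b)$ of $b$ and $z$, for $c\in\Q$, by
\[
\phi_c=1\quad(0\le c<1),\qquad\phi_{c+1}(b)=(b-cz)\,\phi_c(b),
\]
and expand them in $z^{-1}$. The following is a twisted form of the hypergeometric series in \cite{Giv,CCIT}.

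\begin{definition}
The \define{hypergeometric operator} sends $w\in W_{\mu,\nu}\subseteq\cW$ to
\begin{equation}\label{e:I}
I(w)=\sum_cQ^{c(\nu)-c}\prod_o\phi_{c_o}(b_o)\cdot\sy^{-\lfloor c\rfloor}w .
\end{equation}
The sum is over all $c$ supported in $\mu^\perp$ with $\nu(c)=\nu$ and $\{c\}\in\Bx$. We extend $I$ linearly in $z$ and $Q$.
\end{definition}

We also need a version at a point $\zeta\in T_F^\gamma$, where $F$ is a $\gamma$-invariant face. Let $T_{\nu,\zeta}$ be the fibre over $\zeta$ of the projection $T_\nu\to T_F$, and put
\[
\cW_\zeta=\bigoplus_{\nu\in F^*\cap\bar N}H^0(T_{\nu,\zeta},\C).
\]
The operators $\sy_o$, $b_o$ and $\nabla_o$ are defined as before for $o\subseteq F^*$. Formula \eqref{e:I}, with $c$ supported in $F^*$, defines an operator $I_\zeta$ on $\cW_\zeta$. Let $r_\zeta\colon\cW\to\cW_\zeta$ be restriction of functions if $\mu\in F$ and $\nu\in F^*$, and zero on the other summands.

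\begin{lemma}\label{l:I}
The operator $I$ takes values in $\cW((z^{-1}))[[Q]]$, and its constant term in $Q$ is an automorphism of $\cW[z]$. Moreover,
\[
I\circ\nabla_o=(z\vartheta_o+b_o)\circ I .
\]
The same statements hold for $I_\zeta$. We have $\sx^mI=I\sx^m$ and $r_\zeta I=I_\zeta r_\zeta$.
\end{lemma}
\begin{proof}
If $c$ is a positive integer, then $b$ divides $\phi_c(b)$. So a term of \eqref{e:I} vanishes unless the orbits with $c_o\notin\Z_{\le0}$ span a cone. In that case $c(\nu)-c$ is non-negative outside this cone, and hence lies in the Mori cone. The term with $c=c(\nu)$ is polynomial in $z$, and equals $w$ plus terms with smaller $\deg\nu$. This proves the first assertion.

The operator $z\vartheta_o+b_o$ multiplies the term of index $c$ by $z\,c_o(\nu)+(b_o-c_oz)$. If $o\subseteq\mu^\perp$, the second summand turns it into the term of index $c+1_o$ in $I(b_o^Qw)$. If $o\not\subseteq\mu^\perp$, both sides vanish. This proves the differential equation.

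Put $\mu'=\mu+\bar m$. The operator $\sx^m$ kills the term of index $c$ unless $c_o\in\Z_{\le0}$ for all $o\not\subseteq(\mu')^\perp$. Since
\[
0\le\langle\mu',\nu\rangle=\sum c_o\langle\mu',\bar v_o\rangle,
\]
this forces $\langle\mu',\nu\rangle=0$ and forces $c$ to be supported in $(\mu')^\perp$. The surviving terms are those of $I(\sx^mw)$. The same argument, with $\mu'$ an invariant point in the relative interior of $F$, applies to $r_\zeta$.
\end{proof}

There is a unique factorization $I=J\circ\Xi$, where $J=1+O(z^{-1})$ is congruent to $1$ modulo $Q$, and $\Xi$ is an automorphism of $\cW[z][[Q]]$. Indeed, $\Xi_0$ is the constant term of $I$. In order $Q^\beta$, the lower orders determine $J_\beta+\Xi_\beta\Xi_0^{-1}$, and we separate the negative and non-negative powers of $z$. We define
\[
\Lambda=\sum_{\beta\ne0}Q^\beta\Lambda_\beta
\]
to be the coefficient of $z^{-1}$ in $J$. In the same way, $I_\zeta$ gives $J_\zeta$, $\Xi_\zeta$ and $\Lambda_\zeta$. The recursion shows that $\Xi$ and $\Lambda$ preserve $\mu$ and commute with all $\sx^m$, and that
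\begin{equation}\label{e:restrict}
r_\zeta\Lambda=\Lambda_\zeta r_\zeta .
\end{equation}
The operator $I$ is homogeneous for $\deg\nu$ if $z$ has degree one. Hence $\Lambda$ raises $\deg\nu$ by one, and $\Xi|_{z=1}$ does not raise it.

By Lemma~\ref{l:I}, $\Xi\nabla_o\Xi^{-1}=J^{-1}(z\vartheta_o+b_o)J$. The left side preserves polynomials in $z$, and the right side is $z\vartheta_o+b_o+\vartheta_o(\Lambda)+O(z^{-1})$. Therefore
\begin{equation}\label{e:normal}
\Xi\nabla_o\Xi^{-1}=J^{-1}(z\vartheta_o+b_o)J=z\vartheta_o+b_o+\vartheta_o(\Lambda).
\end{equation}
The vector field $\sum\langle\xi,\bar v_o\rangle\vartheta_o$ kills $\C[[Q]]$. The corresponding combination of the equations \eqref{e:normal} gives
\begin{equation}\label{e:linear}
\Xi\circ(z\langle\xi,\nu\rangle+b^Q_\xi)=b_\xi\circ\Xi,\qquad\Lambda b_\xi=b_\xi\Lambda .
\end{equation}
Thus each $\Lambda_\beta$ is an endomorphism of $K$ of bidegree $(1,1)$ which commutes with $\partial(\mu+a^f,b)$, $\partial(a^f,b)$ and $\partial(a^0,b)$.

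\begin{proposition}\label{p:B}
The groups $H^*((X^*)^\gamma)$ have unipotent monodromy around $\{u=0\}\subseteq B^\gamma$. Let $\cH_\gamma$ be the completion along $\{u=0\}$ of their Deligne extension, with degree and Hodge filtration shifted by the age. There is a natural isomorphism
\[
\det(M^\gamma)\otimes\cH_\gamma\cong H(K,\partial(a^0,b))\otimes\cR_\gamma .
\]
It carries the Gauss-Manin connection to $\dd+\sum_ob_o\,\dd\log Q_o+\dd\Lambda$, and carries $F^r\cH^i_\gamma$ to the sum of the pieces with $n-p+q=i$ and $n-p\ge r$.
\end{proposition}
\begin{proof}
Consider $K\otimes\cO$ on our neighbourhood of $\{u=0\}$, with differential $\partial(a^0,\nu+b^Q)$ and the decreasing filtration by $n-p$. It has the logarithmic connection
\[
\dd+\sum_o\big(c_o(\nu)+b_o^Q\big)\,\dd\log Q_o .
\]
Where $u\ne0$, its cohomology is $\det(M^\gamma)\otimes H^*((X^*)^\gamma)$ with the Hodge filtration and the Gauss-Manin connection. This follows from \eqref{e:duality} and Proposition~\ref{p:cohomology} for $X^*$.

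The graded differential is $\partial(a^0,b^Q)$. By Lemma~\ref{l:rigid} for the mirror and the group $\langle\gamma\rangle$, every fibre of the graded complex is isomorphic to $(K,\partial(a^0,b))$. Each $K^{p,q}$ has finite dimension, so the cohomology of the graded complex is locally free. The spectral sequence degenerates where $u\ne0$, and hence everywhere. The cohomology of $K\otimes\cO$ is therefore a vector bundle, filtered by subbundles, with a logarithmic connection.

Now extend scalars to $\cR_\gamma$. By \eqref{e:linear}, $\Xi|_{z=1}$ is a filtered isomorphism onto $(K,\partial(a^0,b))\otimes\cR_\gamma$. By \eqref{e:normal}, it carries the connection to the stated one; here we use that $u\,\partial/\partial u=\sum_o\lambda_o\vartheta_o$ on $\C[[Q]]$, where $\lambda_o$ is the value of $\lambda$ on $o$. The residue $\sum\lambda_ob_o$ has bidegree $(1,1)$, so it is nilpotent. Hence the monodromy is unipotent, and our bundle is the Deligne extension.
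\end{proof}

\section{Twisted quasimaps}\label{s:quasimaps}

It remains to show that $\Lambda$ counts curves. We do this first on slices of $Z$, then on $Z$, and finally on $X$.

Put $\hat G=G\rtimes\langle\gamma\rangle$. The quotients of $Z$, $Y$ and $X$ by $\langle\gamma\rangle$ are GIT quotients of affine schemes by $\hat G$, with stability given by $\lambda$. A quasimap is a representable map from a twisted curve to the full quotient stack, such that only finitely many points go to the unstable locus, none of them a node or a marking. The stacks of $0^+$-stable quasimaps are proper over the affine quotient. They carry virtual classes when the affine scheme is a local complete intersection \cite[Theorem~2.7]{CCK}.

Let $\cQ_\beta(\,\cdot\,)$ be the stack of such quasimaps of genus zero and degree $\beta\ne0$, with two markings and with monodromy in $G\gamma$ at the first. Their sources are chains of rational curves, marked at the two ends. As in \cite{CCK}, let $\tilde\ev_*$ be push-forward to the rigidified inertia stack, multiplied by the order of the isotropy group and followed by inversion. We put
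\[
\Lambda^X_\beta(\alpha)=\tilde\ev_{2*}\big(\ev_1^*\alpha\cap[\cQ_\beta(X)]^\vir\big),\qquad\alpha\in H^*(X^\gamma),
\]
and similarly for other targets.

Fix $\zeta\in T_F^\gamma$. Let $V_\zeta$ be the fibre over $\zeta$ of $\C^{R\cap F^*}\times(\C^*)^{R\setminus F^*}\to T_F$, and let $Z_\zeta=[V_\zeta^{ss}/G]$. Let $S^F$ be the identity component of the stabilizer of $\zeta$ in $S$. By Lemma~\ref{l:fixed}, the components of $Z_\zeta^\gamma$ correspond to the components of the $T_{\nu(c),\zeta}$, for $c\in\Bx$ supported in $F^*$. The $S^F$-equivariant cohomology of such a component is the Stanley-Reisner ring of the closed star of $\nu(c)$ in $(F^*)^\gamma$. As in \eqref{e:box}, we obtain
\[
H^*_{S^F}(Z_\zeta^\gamma)=\cW_\zeta,
\]
where $D_o$ acts as $b_o$.

\begin{proposition}\label{p:local}
On $\cW_\zeta$ we have $\sum_\beta Q^\beta\Lambda_\beta^{Z_\zeta}=\Lambda_\zeta$.
\end{proposition}
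\begin{proof}
Fix $c^0\in\Bx$ supported in $F^*$. Put $\nu=\nu(c^0)$, and let $r$ be the order of $e(c^0)\gamma$. Let $\mathcal G_\beta$ be the stack of representable maps of degree $\beta$ to $[V_\zeta/\hat G]$ from twisted curves of the following shape. One component is parametrized by $\P^1$, with coordinate $s$. It has an orbifold point of order $r$ at $0$, with monodromy $\tilde T$-conjugate to $e(c^0)\gamma$. At $\infty$ is attached a possibly empty chain of rational curves of non-zero degree, ending in a marking. Only finitely many points map to the unstable locus. These exclude the nodes and the marking, but may include $0$.

Apart from the orbifold point at $0$, this is the one-pointed graph space of \cite{CCK} with the marking over $\infty$. The proof of \cite[Theorem~2.7]{CCK} shows that $\mathcal G_\beta$ is a Deligne-Mumford stack with a perfect obstruction theory, proper over the affine quotient. The point $0$ matters only in the last step of the valuative criterion. There a map to $[V_\zeta/\hat G]$ must be extended across finitely many points of a regular surface, and such an extension exists and is unique \cite[Lemma~4.3.2]{CKM}. At $0$, we apply this fact in the chart with coordinate $s^{1/r}$. The extension is equivariant by uniqueness. It is representable because the conjugacy class of a homomorphism from a finite cyclic group to $\hat G$ is constant in families.

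Let $w\in H^0(T_{\nu,\zeta},\C)$, and let $P$ be a polynomial in variables indexed by the orbits in $F^*$. The value of a map at $0$ is a pair $(t,x)$ as in Lemma~\ref{l:fixed}, with $x$ possibly unstable. We normalize the coordinates of $x$ outside $F^*$ to be $1$. Then $t$ lies in a well-defined component of $T_{\nu,\zeta}$, so $w$ is a locally constant function on $\mathcal G_\beta$. Let $\C^*$ rotate $\P^1$, with weight $z$ on the tangent line at $0$. Evaluation at the marking is proper and invariant, so
\begin{equation}\label{e:capped}
\sum_\beta Q^\beta\,\tilde\ev_*\big(w\,P(\ev_0^*D_o)\cap[\mathcal G_\beta]^\vir\big)\in\cW_\zeta[z][[Q]].
\end{equation}
We compute this by virtual localization \cite{GP}. A fixed map consists of a fixed map on the parametrized component and an arbitrary two-pointed quasimap on the chain. As in \cite[\S4]{CCK}, smoothing the node shows that \eqref{e:capped} equals $\Psi(I')$. Here $I'$ is the contribution of the maps without a chain, and
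\[
\Psi(\alpha)=\alpha+\sum_{\beta\ne0}Q^\beta\,\tilde\ev_{2*}\Big(\frac{\ev_1^*\alpha}{-z-\psi_1}\cap[\cQ_\beta(Z_\zeta)]^\vir\Big).
\]

We now determine $I'$. The identity component of $\hat G$ is a torus. So a $\hat G$-bundle on the parametrized component is given by its monodromy $\tilde t\,e(c^0)\gamma\,\tilde t^{-1}$ at $0$ and a transition function $s^{-\beta}$, where $\beta$ is a $\gamma$-invariant rational cocharacter of $G$. The coordinates outside $F^*$ vanish nowhere, so $\beta$ is supported in $F^*$. Put $c=c^0-\beta$. The inverse of the monodromy at $\infty$ is $\tilde t\,e(c)\gamma\,\tilde t^{-1}$, with the same $\tilde t$, and its centralizer is the automorphism group of the bundle.

The sections of the bundle associated with $\C^o$ have a monomial basis. Its elements are multiples of $s^{(c^0_o+j)/|o|}$, one for each integer $j$ with $0\le j\le-c_o$. The first cohomology has a basis of the same form, with $-c_o<j<0$. The monomial of index $j$ has equivariant weight
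\[
\big(D_o-(c_o+j)z\big)/|o| .
\]
The Lie algebra of $G$ and the tangent space of $T_F$ give no moving weights. The fixed maps are those which are constant in the frame at $\infty$, that is, those which involve only $j=-c_o$. They form the substack of $Z_c\cap Z^\gamma_\zeta$ on which the coordinates with $c_o\in\Z_{>0}$ vanish. Each of these conditions contributes a further factor $D_o/|o|$. Altogether, the contribution of degree $\beta$ for $P=1$ is
\[
Q^{c^0-c}\,w(t)\prod_o|o|^{-\lfloor c_o\rfloor}\,\phi_{c_o}(D_o)\qquad\text{on }Z_c\cap Z_\zeta^\gamma .
\]
By Lemma~\ref{l:fixed}(2), passing from $Z_c$ to $Z_{c+1_o}$ replaces $w$ by $\sy^vw$, for $v\in o$. Since $\sy_o=|o|\,\sy^v$, passing to $Z_{\{c\}}$ turns the expression above into the term of index $c$ in \eqref{e:I}. The class $\ev_0^*D_o$ restricts to $D_o+\beta_oz$. By Lemma~\ref{l:I}, we conclude that
\[
I'=P(z\vartheta_o+b_o)\,I_\zeta(w)=I_\zeta\big(P(\nabla_o)w\big).
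\]

Modulo $Q$, the elements $P(\nabla_o)w$ span $\cW_\zeta[z]$ over $\C[z]$, by \eqref{e:box} and induction on $\deg\nu$. So \eqref{e:capped} shows that $\Psi I_\zeta$ preserves $\cW_\zeta[z][[Q]]$. The same is then true of $\Psi J_\zeta=\Psi I_\zeta\Xi_\zeta^{-1}$, which has the form $1+O(z^{-1})$. Hence $\Psi J_\zeta=1$, and we compare coefficients of $z^{-1}$.
\end{proof}

The two evaluation maps on $\cQ_\beta(Z)$ are proper, and agree after composition with $\pi$. Hence $\Lambda^Z_\beta$ is induced by a morphism $R\pi_*\C_{Z^\gamma}\to R\pi_*\C_{Z^\gamma}$, up to shifts, in the derived category of $Z_0^\gamma$ \cite[\S8.6]{CG}. In particular, it acts on $H^*(Z^\gamma,f)$.

To determine this action, choose a splitting $S=S_F\times S^F$, and let $\Phi_\zeta$ be the fibre of $Z^\gamma\to Z_0$ over $\zeta$. A one-parameter subgroup of $S^F$ contracts $Z_\zeta^\gamma$ to $\Phi_\zeta$, so these spaces have the same cohomology. Pull-back along the action map $S_F\times\Phi_\zeta\to Z^\gamma$ gives
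\[
\rho_\zeta\colon H^*(Z^\gamma,f)\to H^*(S_F,f)\otimes H^*(Z^\gamma_\zeta),
\]
where $S_F$ maps to $Z_0$ as a finite cover of the orbit of $\zeta$.

\begin{lemma}\label{l:injective}
The maps $\rho_\zeta$, for $\zeta\in Z_0^\gamma$, are jointly injective.
\end{lemma}
\begin{proof}
The $S$-orbits form a Whitney stratification of $Z_0^\gamma$. For a complex $\mathcal K$ constructible with respect to it, put $\mathbb F(\mathcal K)=H^*(Z_0^\gamma,\{\re f<0\};\mathcal K)$. Scaling contracts $Z_0^\gamma$ to its vertex. So $\mathbb F(\mathcal K)$ is the stalk at the vertex of $R\Gamma_{\{\re f\ge0\}}\mathcal K$, that is, of the complex of vanishing cycles of $f$. This complex is supported at the vertex by \eqref{e:nocrit}, and it is perverse if $\mathcal K$ is \cite[\S10.3]{KS}. Thus $\mathbb F$ is exact on perverse sheaves.

By the decomposition theorem \cite{BBD}, $R\pi_*\C_{Z^\gamma}$ is a sum of shifts of intermediate extensions $j_{!*}\mathcal L$, where $j$ is the inclusion of an orbit and $\mathcal L$ is a shifted local system. Since $j$ is affine, $j_{!*}\mathcal L$ is a perverse subsheaf of $Rj_*\mathcal L$. Restriction to this orbit is therefore injective on $\mathbb F(j_{!*}\mathcal L)$. It follows that $H^*(Z^\gamma,f)$ injects into the sum of the groups $H^*(\pi^{-1}(S\zeta),f)$. Each of these injects into the corresponding group for the finite cover $S_F\times\Phi_\zeta$.
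\end{proof}

\begin{proposition}\label{p:global}
Under \eqref{e:iota}, the operator $\Lambda^Z_\beta$ on $H^*(Z^\gamma,f)$ corresponds to $\Lambda_\beta$.
\end{proposition}
\begin{proof}
The map $S_F\times Z^\gamma_\zeta\to Z^\gamma$ is obtained by an \'etale base change over $Z_0^\gamma$. The same base change turns $\cQ_\beta(Z)$ into $S_F\times\cQ_\beta(Z_\zeta)$. The virtual classes agree, because the flat bundle given by the tangent space of $T_F$ has no first cohomology on a rational chain. Hence
\begin{equation}\label{e:rho}
\rho_\zeta\,\Lambda^Z_\beta=(1\otimes\Lambda^{Z_\zeta}_\beta)\,\rho_\zeta .
\end{equation}

We claim that $\rho_\zeta$ is induced by the map of complexes
\[
K\to\Omega^\bullet(S_F)\otimes H^*(Z_\zeta^\gamma),\qquad w\otimes\omega\mapsto(x^\mu\omega)|_{S_F}\otimes[r_\zeta w]\quad(w\in W_{\mu,\nu}),
\]
where the brackets denote the non-equivariant class. The cohomology of $\Phi_\zeta$ is pure, since $\Phi_\zeta$ is complete and $Z_\zeta^\gamma$ is an orbifold. It therefore injects into the sum of the cohomology groups of the irreducible components $\Phi'$ of $\Phi_\zeta$, and we may check the claim on $S_F\times\Phi'$. This is an open subset of an orbit closure in $Z^\gamma$. The resolution $\mathcal C$ from Proposition~\ref{p:cohomology} restricts to the tensor product of $\Omega^\bullet_{S_F}$ with the analogous resolution on $\Phi'$, compatibly with restriction of forms. The global sections of the latter resolution form the Koszul complex of the free module $H^*_{S^F}(\Phi')$. Its cohomology is $H^*(\Phi')$, in exterior degree zero, with $y_o$ representing $D_o$. This proves the claim.

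By the claim, \eqref{e:restrict} and Proposition~\ref{p:local}, equation \eqref{e:rho} also holds with $\Lambda_\beta$ in place of $\Lambda^Z_\beta$. Now apply Lemma~\ref{l:injective}.
\end{proof}

We next pass from $Z$ to $X$. For ambient classes, the following comparison is due to Heath and Shoemaker \cite{HS}. Let $\mathsf a$ be the age of $E^\vee$, a locally constant function on $Y^\gamma$, and put $\iota'=e(-\mathsf a/2)\,\iota$.

\begin{proposition}\label{p:Serre}
Suppose that the equations of $X$ form a regular sequence in the Cox ring of $Y$. Then $\Lambda^Z_\beta\,\iota'=e(c_1(E)\cdot\beta/2)\,\iota'\Lambda^X_\beta$.
\end{proposition}
\begin{proof}
We compare the contributions of one connected component of $\cQ_\beta(Y)$. Let $\varpi$ be its universal curve, with markings $x_1$ and $x_2$, and let $\cE$ be the bundle on it associated with $E$. Each orbit of $\gamma$ on $\{1,\dots,k\}$ gives a summand of $\cE$. This summand is the direct image of a line bundle $\mathcal L$ on a connected \'etale cover, which is again a chain. Since the $L_j$ are globally generated, $\mathcal L$ has non-negative degree on every component. So a section of $\mathcal L^{-1}$ vanishes either everywhere or nowhere. The dualizing sheaf of a chain is $\cO(-x_1-x_2)$. By Serre duality, $H^1(\mathcal L)=0$, and $H^1(\mathcal L(-x_1-x_2))=0$ unless $\mathcal L$ is trivial.

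The bundle $\mathcal L$ is trivial exactly when it has degree zero and trivial isotropy at $x_1$. This condition is locally constant. Write $E=E_0\oplus E_1$, where $E_0$ collects the orbits for which it holds. Then $\varpi_*\cE_0\cong\ev_1^*E_0^\gamma\cong\ev_2^*E_0^\gamma$, and there is an exact sequence of vector bundles
\[
0\to\mathcal N\to\varpi_*\cE_1\to\ev_1^*E_1^\gamma\oplus\ev_2^*E_1^\gamma\to0,\qquad\mathcal N=(R^1\varpi_*\cE_1^\vee)^\vee .
\]
Regard $\alpha\in H^*(X^\gamma)$ as a class on $Y^\gamma$ with support in $X^\gamma$, and put
\[
\alpha'=\tilde\ev_{2*}\big(\ev_1^*\alpha\cdot c_{\mathrm{top}}(\mathcal N)\cap[\cQ_\beta(Y)]^\vir\big).
\]
This class is supported on the zero locus of the $E_0$-component of $f$.

The virtual class of $\cQ_\beta(X)$ is obtained from that of $\cQ_\beta(Y)$ by the localized Euler class of $\varpi_*\cE$ \cite{KKP}. So the contribution to $\iota\Lambda^X_\beta\alpha$ is $\alpha'$ times the Euler class of $E_1^\gamma$, localized by $f$. On the other hand, $\cQ_\beta(Z)$ is the total space of $\varpi_*\cE_0^\vee$, with relative obstruction bundle $\mathcal N^\vee$. So the contribution to $\Lambda^Z_\beta\iota\alpha$ is $(-1)^{\rk\mathcal N}\alpha'$ times the Euler class of $(E_1^\gamma)^\vee$, localized by the tautological section on $Z^\gamma$.

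The bundle $E_1^\gamma$ is a sum of line bundles. For one of them, let $s_j$ be the component of $f$ and let $p_j$ be the fibre coordinate. The classes of $\{s_j=0\}$ and $\{p_j=0\}$ add up to zero in cohomology with support in $\{\re s_jp_j\ge0\}$, because their sum is pulled back from $H^2(\C,\{\re<0\})=0$. On the support of $\alpha'$ we have $f=\sum s_jp_j$. Hence the two contributions agree in $H^*(Z^\gamma,f)$ up to a sign, with exponent
\[
\rk\mathcal N+\rk\ev_2^*E_1^\gamma=\rk\ev_2^*E^\gamma-\chi(\cE^\vee)=c_1(E)\cdot\beta+\mathsf a_{\mathrm{in}}-\mathsf a_{\mathrm{out}} .
\]
The last equality is orbifold Riemann-Roch, and $\mathsf a_{\mathrm{in}}$ and $\mathsf a_{\mathrm{out}}$ are the values of $\mathsf a$ on the source and target components. Replacing $\iota$ by $\iota'$ removes these two terms.
\end{proof}

We can now describe the quantum connection. For curves in $X$ and its quotients, we use the Novikov variables $e(c_1(E)\cdot\beta/2)\,Q^\beta$. Since $X$ is Calabi-Yau, its small $I$-function \cite{Giv,CCK} has the form $\omega_0+\omega_1z^{-1}+O(z^{-2})$. Here $\omega_0$ is a scalar series with constant term $1$, and $\omega_1$ has coefficients in the ambient part of $H^{1,1}_1(X)$. The usual \define{mirror map} of $X$ is $\tau=\omega_1/\omega_0$.

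Let $\star$ be the quantum product of $[X/\langle\gamma\rangle]$ at $\tau$. The space $H^*(X^\gamma)$ is a summand of the Chen-Ruan cohomology of this orbifold, and is preserved by multiplication with classes from the sector of $1\in\langle\gamma\rangle$. The \define{quantum connection} on $H^*(X^\gamma)\otimes\cR_\gamma$ is
\[
\dd+\sum_o(D_o\star)\,\dd\log Q_o+(\dd\tau\star).
\]

\begin{corollary}\label{c:A}
The isomorphism \eqref{e:iota}, with $\iota'$ in place of $\iota$, carries the quantum connection to $\dd+\sum_ob_o\,\dd\log Q_o+\dd\Lambda$.
\end{corollary}
\begin{proof}
The operators to be compared are flat as $f$ varies, by deformation invariance and Proposition~\ref{p:cohomology}(3). So we may take $f$ general among the invariant polynomials. For $f=\sum_jx^{(0,e_j)}$, the equations in the Cox ring are products of disjoint sets of variables. Hence a general invariant $f$ defines a reduced complete intersection, and quasimap theory applies to $X$.

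Zhou's theorem \cite[Corollary~1.11.3]{Zhou} concerns genus zero invariants with at least two markings. It states that the $0^+$-stable quasimap potential is the Gromov-Witten potential with its argument shifted by the polynomial part of $zI(z)-z$ at $z=-\psi$, where $I(z)$ is the small $I$-function of the target. The curves which define this function have at most one orbifold point, so every $\langle\gamma\rangle$-torsor on them is trivial. Thus $[X/\langle\gamma\rangle]$ has the same $I$-function as $X$, and the shift is $(1-\omega_0)\psi+\omega_1$. For two-point functions, the dilaton equation replaces this shift by $\tau$.

We conclude that $\Lambda^X=\sum_\beta e(c_1(E)\cdot\beta/2)\,Q^\beta\Lambda^X_\beta$ is the Hessian of the Gromov-Witten potential at $\tau$, viewed as an operator on $H^*(X^\gamma)$. Applying $\vartheta_o$ and the divisor equation gives
\[
\big(D_o+\vartheta_o(\tau)\big)\star\;=\;D_o\cup{}+\vartheta_o(\Lambda^X).
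\]
The result now follows from Propositions~\ref{p:cohomology}(2), \ref{p:global} and~\ref{p:Serre}.
\end{proof}

\section{Applications to mirror symmetry}\label{s:mirror}

We now let $\gamma$ vary, and combine the two computations. An element $h\in\Gamma$ carries each of $X^\gamma$, $M^\gamma$, $\cR_\gamma$ and $\cH_\gamma$ to the corresponding object for $h\gamma h^{-1}$.

\begin{theorem}\label{t:mirror}
Let $\Gamma$ be a finite group of lattice automorphisms which permutes the parts of a nef-partition, and preserves projective simplicial fans $\Sigma$ and $\Sigma^*$ as in Section~\ref{s:cones}. Let $X$ be the $n$-dimensional Calabi-Yau orbifold defined by a non-degenerate, $\Gamma$-invariant polynomial, and let $X^*$ be the mirror family. Then there are isomorphisms of $\cR_\gamma$-modules
\[
\Mir_\gamma\colon H^*(X^\gamma)\otimes\cR_\gamma\longrightarrow\det(M^\gamma)\otimes\cH_\gamma\qquad(\gamma\in\Gamma)
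\]
with the following properties.
\begin{enumerate}
\item $\Mir_\gamma$ carries the quantum connection to the Gauss-Manin connection.
\item $\Mir_\gamma$ carries the sum of the $H^{p,q}_\gamma(X)\otimes\cR_\gamma$ with $n-p+q=i$ and $n-p\ge r$ onto $\det(M^\gamma)\otimes F^r\cH^i_\gamma$.
\item $h\circ\Mir_\gamma=\Mir_{h\gamma h^{-1}}\circ h$ for all $h\in\Gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
The coefficients of the quantum connection are algebraic correspondences of bidegree $(1,1)$. They therefore commute with the identification of $H^*(X^\gamma)$ with its associated graded space given by the Hodge decomposition. By Proposition~\ref{p:cohomology}(1) and Corollary~\ref{c:A}, we may identify $H^*(X^\gamma)$ with $H(K,\partial(a^f,b))$, and the quantum connection with $\dd+\sum b_o\,\dd\log Q_o+\dd\Lambda$.

The automorphism $\theta$ of Lemma~\ref{l:rigid} preserves $\nu$ and commutes with the $\sy^v$. So it commutes with $b_o$, and gives a bigraded isomorphism
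\[
H(K,\partial(a^f,b))\cong H(K,\partial(a^0,b)).
\]
It also commutes with $I$, and hence with $\Lambda$. To see this, expand the term of index $c$ in \eqref{e:I} in monomials in the $b_o$. Let $\nu'$ be the degree of the target of a non-zero resulting term, and put $F'=C\cap(\nu')^\perp$. By the argument in Lemma~\ref{l:I}, both $\nu$ and the support of $c$ are orthogonal to $F'$. So this term is a constant times the projection to $W_{F',\nu}$ followed by translation by an element of $N\cap(F')^\perp$. Both operations commute with $\theta$ by construction.

We now compose with the isomorphism of Proposition~\ref{p:B}. This gives (1) and (2). All the maps used are natural except $\theta$, which commutes with $C(\gamma)$. We obtain (3) by choosing $\theta$ for one element of each conjugacy class and transporting it to the others.
\end{proof}

Restrict the parameters to the fixed locus $B^\Gamma$, and let $\cR_\Gamma$ be the corresponding ring of series. The Chen-Ruan cohomology of $[X/\Gamma]$ is the invariant part of $\bigoplus_\gamma H^*(X^\gamma)$.

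\begin{corollary}\label{c:quotient}
The quantum connection of $[X/\Gamma]$ on its whole Chen-Ruan cohomology, pulled back to $\cR_\Gamma$ by the mirror map, is isomorphic to the Gauss-Manin connection on
\[
\Big(\bigoplus_{\gamma\in\Gamma}\det(M^\gamma)\otimes\cH_\gamma\otimes_{\cR_\gamma}\cR_\Gamma\Big)^\Gamma ,
\]
compatibly with filtrations. If every centralizer $C(\gamma)$ acts on $M^\gamma$ with determinant one, this is the Gauss-Manin connection on the Chen-Ruan cohomology of $[X^*/\Gamma]$. This condition holds, for instance, for groups of odd order and for cyclic subgroups of $\SL(M)$.
\end{corollary}
\begin{proof}
Consider a $\Gamma$-torsor on a twisted curve of genus zero, with monodromy $\gamma$ at the first marking and trivial monodromy at all markings after the second. Its structure group reduces to $\langle\gamma\rangle$. So the relevant stacks of stable maps to $[X/\langle\gamma\rangle]$ are pulled back from those for $[X/\Gamma]$, with their virtual classes, along the finite \'etale map $[X^\gamma/\langle\gamma\rangle]\to[X^\gamma/C(\gamma)]$. The quantum connection of $[X/\Gamma]$ is therefore the invariant part of the sum of the connections in Theorem~\ref{t:mirror}.

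The last assertion is clear for groups of odd order. A generator of a cyclic subgroup of $\SL(M)$ has a $(-1)$-eigenspace of even dimension, and each $M^\gamma_\C$ either contains this eigenspace or meets it in zero.
\end{proof}

Passing to graded pieces in Theorem~\ref{t:mirror} gives the following statement. For $k=1$, $\gamma=1$ and smooth ambient varieties, it is \eqref{e:Stapledon}.

\begin{corollary}\label{c:characters}
For every $\Gamma$-invariant, non-degenerate member of the mirror family, we have $H^{p,q}_\gamma(X)\cong\det(M^\gamma)\otimes H^{n-p,q}_\gamma(X^*)$ as representations of $C(\gamma)$.
\end{corollary}

\begin{remark}
The factor $\det(M^\gamma)$ is of the same nature as the discrete torsion found by Vafa and Witten for torus orbifolds \cite{VW}. It is also closely related to the parity condition of Ebeling and Gusein-Zade \cite{EG}; see also \cite{PWW}. It cannot be dropped for $\Gamma\subseteq\SL(M)$, although it is absent from \cite[Conjecture~6.7]{Sta}.

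Indeed, let $X$ be the Fermat quintic, $\gamma=(12)(34)$ and $h=(13)(24)$. Then $h$ preserves both components of $X^\gamma$, so it acts trivially on $H^{1,1}_\gamma(X)$. The space $H^{2,1}_\gamma(X^*)$ consists of the holomorphic differentials on the genus two curve $2x+2y+(xy)^{-2}+\psi=0$. Here $h$ exchanges $x$ and $y$. The quotient is rational, with coordinate $xy$, so $h$ acts by $-1$. The computation in \cite[Section~8]{Sta} omits this sign.
\end{remark}

\section{The bicubic threefold}\label{s:bicubic}

We finish with an example in which $\gamma$ acts non-trivially on the Picard group. Let $X\subseteq\P^2\times\P^2$ be a general hypersurface of bidegree $(3,3)$ with a symmetric equation, and let $\gamma$ exchange the factors. The symmetric equations have no base points, so a general one is non-degenerate. For $\Sigma^*$ we use the staircase triangulation of a product of two triangles, which is regular and $\gamma$-invariant.

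The fixed locus $X^\gamma$ is a smooth plane sextic, of age one. Its even cohomology has basis $1_\gamma$ and $H\cdot1_\gamma$, where $H$ is the sum of the two hyperplane classes. After rescaling the variables, the invariant mirror family is
\[
x_1+x_2+\frac{s}{x_1x_2}+x_3+x_4+\frac{s}{x_3x_4}=1,
\]
where $s$ is the Novikov variable of $H$-degree one. With $h_j=1+\frac12+\dots+\frac1j$, the mirror map of $X$ is
\[
\log\mathsf q=\log s+\frac{\sum_{i,j}3(h_{3i+3j}-h_i)\frac{(3i+3j)!}{i!^3j!^3}s^{i+j}}{\sum_{i,j}\frac{(3i+3j)!}{i!^3j!^3}s^{i+j}}=\log s+48s+3474s^2+\cdots .
\]

The fixed locus in the mirror contains the elliptic curve $2(x_1+x_2+s/x_1x_2)=1$. By Corollary~\ref{c:characters}, this curve accounts for all the odd cohomology of $(X^*)^\gamma$. The ratio of its logarithmic period to its holomorphic period is
\[
\mathsf t=\log s+\frac{\sum_j3(h_{3j}-h_j)\frac{(3j)!}{j!^3}(8s)^j}{\sum_j\frac{(3j)!}{j!^3}(8s)^j}=\log s+120s+10656s^2+\cdots .
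\]
Write $H\star1_\gamma=\mathsf k(\mathsf q)\,H\cdot1_\gamma$, so that $\mathsf k(0)=1$. With respect to a flat basis for the quantum connection, the line spanned by $1_\gamma$ has slope $\int\mathsf k\,\dd\log\mathsf q$. Theorem~\ref{t:mirror} identifies this line with the holomorphic differentials on the elliptic curve. Hence the slope is an affine function of $\mathsf t$, and
\[
\mathsf k(\mathsf q)=\frac{\dd\mathsf t}{\dd\log\mathsf q}=1+72\,\mathsf q+7452\,\mathsf q^2+\cdots .
\]

\begin{remark}
As a check, which is not needed above, we compare the coefficient $72$ with a classical count. A curve of bidegree $(1,1)$ rotated by $\gamma$ has the form $t\mapsto(a+tb,\,a-tb)$, for distinct points $a,b\in X^\gamma$. The class $H$ has degree $12$ on $X^\gamma$, and the isotropy has order two. So our formula predicts $72\cdot12/2=432$ ordered pairs $(a,b)$.

The curve lies on $X$ when two forms of bidegrees $(4,2)$ and $(2,4)$ vanish at $(a,b)\in X^\gamma\times X^\gamma$. Both forms vanish doubly along the diagonal, and the residual curves have intersection number $720-144-72=504$. These curves both meet the diagonal in the zeros of one section of $\cO(6)\otimes K_{X^\gamma}^2$, which has degree $72$. This leaves $504-72=432$ pairs.
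\end{remark}

\end{document}
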